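\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cond}[thm]{Condition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CM}{\mathrm{CM}_n(\boldsymbol d)}
\newcommand{\UG}{\mathrm{UG}_n(\boldsymbol d)}
\newcommand{\Bin}{{\sf Bin}}
\newcommand{\Poi}{{\sf Poi}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Critical window for rigidity in the configuration model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Connectivity is rigidity in dimension one. In every dimension $m\ge2$, we find the limiting probability that a uniform random graph with prescribed degrees is generically rigid. We assume a finite second moment and an explicit condition on the limiting degree distribution, which is sharp up to cases of equality. Once there are enough edges, the only obstructions are paths of vertices of degree $m+1$ that join two vertices of degree $m$. In particular, the random $k$-regular graph is rigid in $\R^m$ whenever $k\ge2m$, as conjectured by Krivelevich, Lew and Michaeli, and it is even globally rigid. A sparse random graph of minimum degree at least $m+1$ is rigid as soon as it has $mn-\binom{m+1}2$ edges. These results follow from a deterministic theorem: for a class of locally tree-like expanders, Maxwell's edge count characterizes rigidity in every dimension.
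\end{abstract}

\maketitle

\section{Introduction}

We study when a random graph on $[n]=\{1,\dots,n\}$ with degree sequence $\boldsymbol d=(d_1,\dots,d_n)$ is rigid in $\R^m$. The configuration model $\CM$ is obtained by giving $d_v$ half-edges to each vertex $v$ and pairing all $\ell_n=\sum_vd_v$ half-edges uniformly at random. Conditioned on having no loops or multiple edges, it is the uniform simple graph $\UG$ with these degrees. Loops and repeated edges add no constraints to a framework, so we state our results for $\UG$. We write $D_n$ for the degree of a uniform vertex and $n_i$ for the number of vertices of degree $i$.

Place the vertices of a graph $G$ at generic points $q_v\in\R^m$, meaning that the coordinates are algebraically independent. A \emph{motion} is a family of velocities $x_v\in\R^m$ such that
\begin{equation}\label{motion}
\la x_u-x_v,\,q_u-q_v\ra=0\qquad\text{for every edge }uv.
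\end{equation}
The motions $x_v=Tq_v+b$ with $T$ skew-symmetric are \emph{trivial}, and $G$ is \emph{rigid} if it has no others. For $n\ge m$, this says that the system \eqref{motion} has rank $mn-\binom{m+1}2$. Equivalently, every continuous deformation that preserves the edge lengths preserves all distances \cite{AR}. The graph is \emph{globally rigid} if the edge lengths determine the points up to an isometry. For $m=1$, rigidity is connectivity.

Let $e(G)$ be the number of edges, and let $t(Y)$ be the number of edges with at least one end in $Y$. Counting equations and unknowns, as Maxwell did, shows that a rigid graph on $n\ge2m$ vertices satisfies
\begin{equation}\label{maxwell}
e(G)\ge mn-\binom{m+1}2,\qquad t(Y)\ge m|Y|\quad\text{whenever }|Y|\le n/2.
\end{equation}
In the plane, a refinement of this count characterizes rigidity \cite{Lam}. For $m\ge3$, the analogous counts are not sufficient in general.

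The case $m=1$ has a long history. Wormald \cite{Wor} and \L uczak \cite{Luc} proved connectivity when all degrees are at least three. Federico and van der Hofstad \cite{FH} found the critical window, in which $n_1$ is of order $\sqrt n$ and $n_2$ is of order $n$. There the graph consists of a giant component and Poisson numbers of lines and cycles, which yields the limiting probability of connectivity. Addario-Berry, Reed and Yuan \cite{ARY} have since bounded the probability of disconnection for arbitrary degree sequences.

For $m=2$, Jackson, Servatius and Servatius \cite{JSS} showed that random $k$-regular graphs with $k\ge4$ are globally rigid. Kasiviswanathan, Moore and Theran \cite{KMT} showed that a giant rigid subgraph appears in $G(n,c/n)$ when the average degree of the $3$-core passes $4$. Both proofs use the planar characterization. Lew, Nevo, Peled and Raz \cite{LNPR} proved that the random graph process becomes rigid in $\R^m$ when its minimum degree reaches $m$. They conjectured that a giant rigid subgraph appears in $G(n,c/n)$ at the constant $c_m$ where the average degree of the $(m+1)$-core passes $2m$. This is also the threshold for $m$-orientability \cite{CSW,FR}. Krivelevich, Lew and Michaeli \cite{KLM1} conjectured that the random $k$-regular graph is rigid in $\R^m$ for all $k\ge2m$, and they proved this for $k\ge501m$ in \cite{KLM2}.

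The closest earlier work is that of Peled \cite{Pel}. He computed the rank of \eqref{motion} up to an error $o(n)$ for random graphs with a given degree distribution. He also located the transition of $G(n,c/n)$ at $c_m$, above which a linear number of vertices move as one body.

An error $o(n)$ in the rank cannot decide rigidity, since a single non-trivial motion destroys it. In this paper we obtain the exact rank, even when the graph has no edge to spare. This extends the critical window of \cite{FH} to every dimension. It also proves the conjecture of \cite{KLM1} and gives the giant rigid subgraph predicted in \cite{LNPR}. We do not use the results of \cite{Pel}.

\medskip
\paragraph{\bf Notation.}
The dimension $m\ge2$ is fixed, and limits are taken as $n\to\infty$. An event holds \emph{whp} if its probability tends to one. For sets of vertices, $e(Y)$ counts the edges inside $Y$, $e(Y,Z)$ counts the edges between $Y$ and $Z$, and $\vol(Y)$ is the sum of the degrees in $Y$. A subscript indicates the graph in which we count. We write $\Bin(n,p)$ and $\Poi(\lambda)$ for binomial and Poisson variables, $a_+=\max\{a,0\}$, and $C$ for constants that may change from line to line.

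\section{Main Results}

For a limiting degree $D$, put $p_i=\P(D=i)$, $d=\E[D]$ and
\begin{equation}\label{Phi}
\Phi(\alpha)=\E\big[(m-\Bin(D,\alpha))_+\big]-\frac d2(1-\alpha)^2,\qquad\alpha\in[0,1].
\end{equation}

\begin{cond}[Critical window for rigidity]\label{cond}
\leavevmode
\begin{enumerate}
\item $D_n\to D$ in distribution, and $\E[D_n^2]\to\E[D^2]<\infty$.
\item $n_i=0$ for $i<m$, and $n_m/\sqrt n\to\rho\in[0,\infty)$.
\item $\ell_n/2\ge mn-\binom{m+1}2$.
\item $m(m+1)p_{m+1}<d$, and $\Phi(\alpha)<0$ for all $\alpha\in(0,1)$.
\end{enumerate}
\end{cond}

Equality is allowed in (3). Under (1), with $\nu=\E[D(D-1)]/d$, it is known \cite{Jan,Hof} that
\begin{equation}\label{simple}
\P(\CM\text{ is simple})\to\exp(-\nu/2-\nu^2/4)>0.
\end{equation}

\begin{thm}[Rigidity threshold for the configuration model]\label{main}
Under Condition \ref{cond},
\[
\lim_{n\to\infty}\P\big(\UG\text{ is rigid in }\R^m\big)=e^{-\Lambda},\qquad
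\Lambda=\frac{m^2\rho^2}{2\,(d-m(m+1)p_{m+1})}.
\]
The number of rigid simple graphs with degree sequence $\boldsymbol d$ is
\[
\frac{(\ell_n-1)!!}{\prod_vd_v!}\exp\Big(-\frac\nu2-\frac{\nu^2}4-\Lambda\Big)(1+o(1)).
\]
\end{thm}

Putting $m=1$ in $\Lambda$ gives the term $\rho^2/(2(d-2p_2))$ of \cite{FH}. The further factor that cycles contribute there has no counterpart for $m\ge2$.

\begin{remark}[Boundary cases]\label{rem}
Assume Condition \ref{cond}(1). By \eqref{maxwell}, rigidity requires (3) and minimum degree at least $m$. If $n_m/\sqrt n\to\infty$, or if $\Phi(\alpha)>0$ for some $\alpha$, then whp $\UG$ is not rigid. Under (2) we have $\Phi(1-y)=\frac12(m(m+1)p_{m+1}-d)y^2+O(y^3)$. So only the cases of equality in (4) are left undecided.
\end{remark}

We next give the two most important special cases.

\begin{thm}[Regular graphs]\label{reg}
If Condition \ref{cond}(1) holds and all degrees are at least $2m$, then whp $\UG$ is rigid in $\R^m$. For every fixed $k\ge2m$, the random $k$-regular graph is whp globally rigid in $\R^m$.
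\end{thm}

For $k<2m$ there are too few edges, so the bound is exact.

\begin{thm}[Minimum degree $m+1$ and cores]\label{core}
\leavevmode
\begin{enumerate}
\item[(a)] Let $mn-\binom{m+1}2\le M=O(n)$. A uniform random graph on $[n]$ with $M$ edges and minimum degree at least $m+1$ is whp rigid in $\R^m$.
\item[(b)] For $c>c_m$, the $(m+1)$-core of $G(n,c/n)$ is whp rigid in $\R^m$.
\end{enumerate}
\end{thm}

All of these come from a deterministic statement. Let $G_n$ be a simple graph on $n$ vertices, where $n$ runs through an infinite set. We consider the following properties.
\begin{itemize}
\item[(P1)] $\lim_{\delta\to0}\limsup_n\max_{|Y|\le\delta n}\vol(Y)/n=0$, and for each $r$ only $o(n)$ vertices lie on cycles of length at most $r$.
\item[(P2)] There is $\delta_0>0$ such that, for large $n$, $e(Y)\le\frac{21}{20}|Y|$ whenever $|Y|\le\delta_0n$.
\item[(P3)] For each $\delta>0$ there is $c>0$ such that, for large $n$, $e(Y,Y^c)\ge cn$ whenever $\delta n\le|Y|\le(1-\delta)n$.
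\item[(P4)] For each $\delta>0$ there is $c>0$ such that, for large $n$, $t(Y)\ge m|Y|+cn$ whenever $\delta n\le|Y|\le(1-\delta)n$.
\end{itemize}
If all degrees are at least $2m$, then (P4) follows from (P3), since $2t(Y)=\vol(Y)+e(Y,Y^c)$.

\begin{thm}[Maxwell's count for locally tree-like expanders]\label{det}
Assume \textup{(P1)--(P4)}. For all large $n$, the graph $G_n$ is rigid in $\R^m$ if and only if it satisfies \eqref{maxwell}.
\end{thm}

\subsection{Outline of the proof}
Section \ref{sec-lines} shows that a small set violates \eqref{maxwell} only if the graph contains a line, and that the number of lines is asymptotically Poisson. Section \ref{sec-counts} verifies (P1)--(P4). Section \ref{sec-rigid} proves Theorem \ref{det} in four steps.
\begin{enumerate}
\item On a locally tree-like graph, counting gives the rank up to $o(n)$.
\item If every large set has a linear surplus of edges, then $n-o(n)$ vertices move as one body.
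\item If there are only $mn+o(n)$ edges, then any linear dependence among the equations involves almost all of them.
\item A body with $n-o(n)$ vertices absorbs the remaining ones.
\end{enumerate}
When there is no surplus, we create one by shrinking a sparse set of edges to length zero while keeping their directions generic. If the equations are then independent, the graph is rigid. Otherwise, by step (3), almost every shrunk edge takes part in a dependence. Its two ends must then have equal velocities, so it imposes $m$ constraints instead of one, and step (2) applies. The main theorems are deduced in Section \ref{sec-proofs}.

\section{Poisson convergence of the number of lines}\label{sec-lines}

A \emph{line} is a path with at least two vertices whose ends have degree $m$ and whose other vertices have degree $m+1$. The vertex set $Y$ of a line satisfies
\begin{equation}\label{line}
t(Y)\le\vol(Y)-(|Y|-1)=m|Y|-1.
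\end{equation}
We assume Condition \ref{cond} throughout this section, and we let $L_k(n)$ be the number of lines with at most $k$ vertices.

\begin{thm}[Poisson convergence of lines]\label{poi}
In $\UG$, for fixed $k$, the variable $L_k(n)$ converges in distribution to $\Poi(\Lambda_k)$, where
\[
\Lambda_k=\frac{m^2\rho^2}{2d}\sum_{i=2}^k\Big(\frac{m(m+1)p_{m+1}}d\Big)^{i-2}.
\]
\end{thm}

\begin{proof}
We compute the $r$th factorial moment in $\CM$ on the event of simplicity. Consider the union of $r$ distinct lines. A component of the union with $x$ vertices, $y$ edges and $a$ vertices of degree $m$ contributes a factor $O(n^{x-y-a/2})$. Here $a\ge2$ and $y\ge x-1$. The factor is therefore $O(1)$, and it is $o(1)$ unless the component is a single line. So only vertex-disjoint lines contribute to the limit.

The expected number of lines with $i$ vertices is
\[
\frac{(mn_m)^2\,(m(m+1)n_{m+1})^{i-2}}{2\ell_n^{\,i-1}}+o(1).
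\]
In the same way, the expected number of ordered $r$-tuples of disjoint lines with at most $k$ vertices each tends to $\Lambda_k^r$.

Given such a tuple, the other half-edges form a configuration model in which $O(1)$ degrees have been lowered. It is simple with the limiting probability \eqref{simple}, and it repeats an edge of the tuple with probability $O(1/n)$. Dividing by \eqref{simple}, we see that the $r$th factorial moment in $\UG$ tends to $\Lambda_k^r$.
\end{proof}

\begin{lem}[Lines are the only small obstructions]\label{small}
There is $\delta_1\in(0,1/2)$ such that the following hold in $\CM$.
\begin{enumerate}
\item[(a)] $\lim_{k\to\infty}\limsup_n\E[L_{\delta_1n}(n)-L_k(n)]=0$.
\item[(b)] Whp, if $L_{\delta_1n}(n)=0$, then $t(Y)\ge m|Y|$ for all $|Y|\le\delta_1n$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\lambda$ with $m(m+1)p_{m+1}/d<\lambda<1$. For small $\delta_1$ and large $n$, the number $\ell'=\ell_n-2m\delta_1n$ satisfies $\ell'\ge n$ and $m(m+1)n_{m+1}/\ell'\le\lambda$. Any $j\le m\delta_1n$ prescribed pairs of half-edges occur with probability at most $(\ell')^{-j}$. The expected number of lines with $i\le\delta_1n$ vertices is thus $O(\lambda^i)$, which proves (a).

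For (b), let $Y$ be an inclusion-minimal set with $t(Y)<m|Y|$, and suppose that $|Y|\le\delta_1n$. It induces a connected subgraph with fewer than $m\delta_1n$ edges. By minimality, each $v\in Y$ has at most $m-1$ edges leaving $Y$. Its degree $k_v$ inside $Y$ is therefore at least $d_v-m+1$.

Call $v$ \emph{ordinary} if $d_v=m+1$ and $k_v=2$, and \emph{special} otherwise. A special vertex satisfies
\begin{equation}\label{special}
d_v=m,\ k_v\ge1,\qquad\text{or}\qquad d_v>m,\ k_v\ge\max\{3,d_v-m+1\}.
\end{equation}
Some vertex is special, since otherwise $t(Y)=m|Y|$. Suppressing the ordinary vertices leaves a multigraph on the special ones, with $j$ edges, where $1\le j\le m\delta_1n$.

To count these subgraphs, we choose the special vertices and their $2j$ half-edges, and pair these in at most $(2j)^j$ ways. We then insert a sequence of ordinary vertices into each pair. The expected number of subgraphs with a given $j$ is at most
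\begin{equation}\label{count}
\sum\ \prod_{v\text{ special}}\binom{d_v}{k_v}\zeta^{k_v},\qquad\zeta^2=\frac{2j}{(1-\lambda)\ell'},
\end{equation}
where the sum is over the choices satisfying \eqref{special} and $\sum k_v=2j$.

For small $\delta_1$ we have $\zeta\le1/4$. The sum of $\binom{d_v}k(2\zeta)^k$ over the values of $k$ allowed by \eqref{special} is then at most $C\zeta$ if $d_v=m$. If $d_v>m$, it is at most
\[
md_v^{m-1}(2\zeta)^{\max\{3,d_v-m+1\}}\le C\zeta^3.
\]
Hence, once $\delta_1$ is small enough, \eqref{count} is at most
\[
4^{-j}\exp(Cn_m\zeta+Cn\zeta^3)\le4^{-j}\exp\big(C\sqrt j+C\sqrt{\delta_1}\,j\big)\le C2^{-j}.
\]

Now fix $j$. A special vertex with $d_v=m$ and $k_v=1$ contributes a factor $O(n_m\zeta)=O(1)$ to \eqref{count}. Any other special vertex contributes $O(n_m\zeta^2+n\zeta^3)=O(n^{-1/2})$. By dominated convergence, whp all special vertices of every such $Y$ are of the first kind. Being connected, $Y$ is then a line.
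\end{proof}

\section{Edge counts in the configuration model}\label{sec-counts}

\begin{prop}[Typical structure]\label{typ}
Assume Condition \ref{cond}. The inequalities in \textup{(P2)--(P4)} hold whp in $\CM$, with deterministic constants. The first part of \textup{(P1)} holds, and for each $r$ whp at most $\sqrt n$ vertices lie on cycles of length at most $r$. The same is true in $\UG$.
\end{prop}

For (P4) we use a known result.

\begin{thm}[Lelarge \cite{Lel}; Leconte, Lelarge and Massouli\'e \cite{LLM}]\label{alloc}
Give each vertex of a configuration model a capacity $w_v\in\{0,\dots,m\}$. Suppose that the degree and capacity of a uniform vertex converge jointly in distribution to $(D,W)$, and that the mean degree converges to $\E[D]\in(0,\infty)$. Then, in probability,
\[
\frac1n\max_Y\Big(\sum_{v\in Y}w_v-t(Y)\Big)\to\max_{\alpha\in[0,1]}\Psi(\alpha),
\]
where $\Psi(\alpha)=\E[(W-\Bin(D,\alpha))_+]-\frac12\E[D](1-\alpha)^2$.
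\end{thm}

This is their theorem on maximum allocations in locally tree-like bipartite graphs, applied to the vertex--edge incidence graph with capacity one at each edge. By Hall's theorem, the maximum on the left is the total capacity minus the size of a maximum allocation. Their formula for the limiting size per vertex is the minimum of
\[
\tfrac12\E[D](1-\alpha^2)+\E\big[W\mathbf 1_{\{\Bin(D,\alpha)>W\}}\big]
\]
over the zeros of $\Psi'$. At a zero of $\Psi'$ this expression equals $\E[W]-\Psi(\alpha)$, and $\Psi$ attains its maximum at such a zero.

\begin{proof}[Proof of Proposition \ref{typ}]
By \eqref{simple}, it suffices to treat $\CM$.

\smallskip\noindent\emph{Property} (P1). We have $\vol(Y)^2\le|Y|\sum_vd_v^2\le Cn|Y|$. The expected number of cycles of length at most $r$ is bounded, because $\E[D_n^2]$ is.

\smallskip\noindent\emph{Property} (P2). Consider a minimal subgraph with $x\le\delta_0n$ vertices and more than $\frac{21}{20}x$ edges. Its degrees $k_v$ are at least two, and it has $x+j$ edges, where $j=\lfloor x/20\rfloor+1\le x$. Put
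\[
\zeta^2=\frac{4x}n,\qquad\gamma=\gamma(x)=\frac1n\max_{|Y|=x}\sum_{v\in Y}d_v^2,\qquad w=\gamma^{-1/2}.
\]
For small $\delta_0$, the expected number of these subgraphs is at most $\sum\prod_{v\in Y}\binom{d_v}{k_v}\zeta^{k_v}$. The sum is over $|Y|=x$ and $k_v\ge2$ with $\sum(k_v-2)=2j$. Note that
\[
\sum_{k\ge2}\binom{d_v}k\zeta^kw^{k-2}\le d_v^2\zeta^2e^{d_v\zeta w},\qquad\zeta w\vol(Y)\le2x,
\]
where the second bound follows from the Cauchy--Schwarz inequality. The expected number is therefore at most
\[
w^{-2j}e^{2x}\,\frac{\big(\zeta^2\sum_vd_v^2\big)^x}{x!}\le C^x\gamma^j.
\]
Since $D_n^2$ is uniformly integrable, this is at most $2^{-x}$ for all $x\le\delta_0n$ if $\delta_0$ is small. It also tends to zero for each fixed $x$. So its sum over $x$ tends to zero.

\smallskip\noindent\emph{Property} (P3). Let $\vol(Y)=a=y\ell_n$. In the range of (P3), $y$ is bounded away from $0$ and $1$. The probability that exactly $j$ edges leave $Y$ is
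\[
2^j\binom{\ell_n/2}j\binom{\ell_n/2-j}{(a-j)/2}\Big/\binom{\ell_n}a
\le(\ell_n+1)\,2^j\binom{\ell_n/2}j\,y^{a/2}(1-y)^{(\ell_n-a)/2}.
\]
The sum of $y^{a/2}(1-y)^{(\ell_n-a)/2}$ over all $Y$ of volume $a$ is at most
\[
\prod_v\big(y^{d_v/2}+(1-y)^{d_v/2}\big)\le\big(y^{3/2}+(1-y)^{3/2}\big)^{n-n_2}.
\]
This is exponentially small, since $n_2=o(n)$. For small $c$, it remains so after we multiply by the other factors and sum over $a$ and $j\le cn$.

\smallskip\noindent\emph{Property} (P4). Let $Y$ minimize $t(Y)-m|Y|$ in the given range. By (P3), whp $e(Y,Y^c)\ge c_0n$ for some $c_0>0$. Delete each edge independently with probability $\theta$, and for each deleted edge give a token to one of its two ends, chosen at random. Let $w_v$ be the positive part of $m$ minus the number of tokens at $v$, and let $t'$ count remaining edges.

An edge that meets $Y$ either remains or gives a token to $Y$, unless it is deleted and its token lands outside $Y$. Hence whp
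\begin{equation}\label{pert}
\sum_{v\in Y}w_v-t'(Y)\ge m|Y|-t(Y)+\theta c_0n/3.
\end{equation}
Given its degrees and capacities, the remaining graph is a configuration model. In their limiting law, each of $D$ half-edges independently remains with probability $1-\theta$ and becomes a token with probability $\theta/2$. With $\beta=\theta/2+(1-\theta)\alpha$, the function in Theorem \ref{alloc} is thus
\begin{align*}
\Psi(\alpha)&=\E[(m-\Bin(D,\beta))_+]-\frac{(1-\theta)d}2(1-\alpha)^2\\
&=\Phi(\beta)+\frac d2\Big(\frac{\theta^2}4+\theta(1-\theta)\alpha(1-\alpha)\Big).
\end{align*}
Since $\Phi$ is continuous and negative on $(0,1)$, we have $\max\Psi\le o(\theta)$ as $\theta\to0$. Fix $\theta$ with $\max\Psi<\theta c_0/6$. Then \eqref{pert} and Theorem \ref{alloc} give $t(Y)-m|Y|\ge\theta c_0n/6$ whp.
\end{proof}

\section{Rigidity of locally tree-like graphs}\label{sec-rigid}

This section is deterministic. Throughout, $G=G_n$ satisfies (P1) and $n$ is large. A set of vertices is \emph{$r$-spread} if its elements are at distance more than $r$ from each other and from every cycle of length at most $r$.

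\begin{lem}[Spread sets and thin subgraphs]\label{basic}
\leavevmode
\begin{enumerate}
\item[(a)] For all $r$ and $\eps>0$ there is $\eps'>0$ such that every set of at least $\eps n$ vertices has an $r$-spread subset of size at least $\eps'n$.
\item[(b)] Assume \textup{(P2)}, and let $K$ be a non-empty subgraph with minimum degree at least two and at most $\delta_0n$ vertices. Then $K$ has a component that is a cycle, or it contains a path on five vertices that all have degree two in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Apply (P1) repeatedly. If $\Delta$ is large, then at most $\eps n/2$ vertices are within distance $r$ of a vertex of degree above $\Delta$ or of a cycle of length at most $r$. The other vertices have $r$-neighbourhoods of bounded size, and we choose among them greedily.

(b) Otherwise $K$ arises from a multigraph with $b$ vertices, $j$ edges and minimum degree at least three by subdividing each edge at most four times. Then $b\le2j/3$, so $K$ has at most $14j/3$ vertices. Its edges outnumber its vertices by $j-b\ge j/3$. This contradicts (P2), as $1/14>1/20$.
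\end{proof}

We now allow some edges to have length zero, a degeneration that comes from Whiteley's vertex splitting \cite{Whi}. Call a set $J$ of edges \emph{admissible} if its edges are at distance more than $10$ from each other and from every cycle of length at most $10$.

In the \emph{$J$-framework}, the points $q_v$ and vectors $z_e$, $e\in J$, are generic subject to $q_u=q_v$ for $uv\in J$. The \emph{row} of an edge $e=uv$ is the linear functional $\la x_u-x_v,a_e\ra$, where $a_e=z_e$ for $e\in J$ and $a_e=q_u-q_v$ otherwise. A \emph{motion} is an $x$ on which all rows vanish. A \emph{stress} is a family $(\omega_e)$ of coefficients of a linear dependence among the rows. A \emph{body} is a set of vertices on which every motion agrees with a trivial one. The case $J=\emptyset$ is the usual one. We use two observations.
\begin{itemize}
\item[$\rhd$] Trivial motions are motions of the $J$-framework. Its matrix is a limit of matrices \eqref{motion} with rescaled rows: take $q_v=q_u-\eps z_{uv}$ for $uv\in J$. So $G$ is rigid if the $J$-framework has rank $mn-\binom{m+1}2$.
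\item[$\rhd$] No edge of $J$ lies in a triangle, so any $m$ or fewer of the vectors $a_e$ at a vertex are linearly independent. Hence the support of a non-zero stress has minimum degree at least $m+1$.
\end{itemize}

Both parts of the next lemma are classical for $J=\emptyset$; see \cite{TW,Con}.

\begin{lem}[Adding a vertex and differentiating a stress]\label{alg}
\leavevmode
\begin{enumerate}
\item[(a)] Let $N$ be a set of $m+1$ vertices at affinely independent points, and let $a,b\in N$. Let $v\notin N$ be a vertex not covered by $J$. Let $\mathcal L$ be a space of functionals that involves neither $x_v$ nor $q_v$ and does not contain $\la x_a-x_b,q_a-q_b\ra$. Then adding the rows of the edges from $v$ to $N$ increases $\dim\mathcal L$ by $m+1$.
\item[(b)] Let $\omega$ be a stress and $x$ a motion of a subgraph in the $J$-framework. Then $\omega_{uv}(x_u-x_v)=0$ for each edge $uv\in J$, and $\sum_u\omega_{uv}(x_u-x_v)=0$ for each vertex $v$ not covered by $J$.
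\end{enumerate}
\end{lem}

\begin{proof}
(a) It suffices to find one position of $v$ for which this holds, and we take $q_v=(q_a+q_b)/2$. The rows from $v$ to $N\setminus\{b\}$ are independent as functions of $x_v$. The rows of $va$ and $vb$ add up to $\frac12\la x_a-x_b,q_a-q_b\ra$.

(b) Let $\mathsf R$ be the matrix of the subgraph. Its rank is constant near generic parameters, so $\omega$ extends to a smooth family of stresses. Differentiating $\omega^{\sf T}\mathsf R=0$ and multiplying by $x$ gives $\omega^{\sf T}(\partial\mathsf R)x=0$. Take the derivative with respect to $z_{uv}$ for the first identity and with respect to $q_v$ for the second.
\end{proof}

The first step bounds the rank through a locally determined spectrum, as in \cite{BLS}, and averages over signs, as in \cite{GG}. For random graphs, rank estimates of this precision are due to Peled \cite{Pel}. We need one that holds for all subgraphs at once.

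\begin{prop}[The rank up to $o(n)$]\label{rank}
Let $J$ be admissible. Let $G'\subseteq G$ be oriented so that all out-degrees are at most $m$, and let $P$ be a set of vertices of out-degree zero. Then the rows of $G'$ in the $J$-framework, with the columns of $P$ removed, have rank at least $e(G')-o(n)$.
\end{prop}

\begin{proof}
Fix $\eps>0$. By (P1), after deleting at most $\eps n$ edges we may assume that $G'$ has degrees bounded by some $\Delta=\Delta(\eps)$. After deleting $o(n)$ more, we may assume that its girth exceeds a constant $g$, to be chosen last. Let $N\le mn$ be the number of edges left.

Take the free parameters to be independent standard Gaussian vectors, which are almost surely generic, and normalize each $a_e$ to a unit vector. Let $V_v\in(0,1]$ be the volume spanned by the vectors $a_e$ of the edges leaving $v$, with $V_v=1$ if there are none. The variables $V_v$ have only finitely many laws, and each $\log V_v$ is integrable, because the logarithm of the absolute value of a non-zero polynomial in Gaussian variables is integrable. We may therefore fix generic parameters with $\sum_v\log(1/V_v)\le Cn$, where $C$ depends only on $m$.

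For $\sigma\in[-1,1]^{N}$, let $\mathsf R_\sigma$ be the matrix whose row for the edge $e$ from $u$ to $v$ is $\la x_u-\sigma_ex_v,a_e\ra$, with the columns of $P$ removed. Then $\|\mathsf R_\sigma\|^2\le2\Delta$, and we want to bound the rank of $\mathsf R_{\mathbf 1}$.

Restrict each $x_v$ to the span of the vectors of the edges leaving $v$, using an orthonormal basis. This turns $\mathsf R_\sigma$ into an $N\times N$ matrix $\mathsf B_\sigma$, with $\mathsf R_\sigma\mathsf R_\sigma^{\sf T}\succeq\mathsf B_\sigma\mathsf B_\sigma^{\sf T}$. The determinant of $\mathsf B_\sigma$ is affine in each $\sigma_e$, and $\mathsf B_{\mathbf 0}$ is block diagonal with determinant $\pm\prod_vV_v$. So there is $\sigma\in\{\pm1\}^N$ with $|\det\mathsf B_\sigma|\ge\prod_vV_v$. For this $\sigma$ and every $\lambda\in(0,1)$,
\begin{equation}\label{lower}
\log\det(\lambda I+\mathsf R_\sigma\mathsf R_\sigma^{\sf T})\ge-2Cn.
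\end{equation}

The trace of $(\mathsf R_\sigma\mathsf R_\sigma^{\sf T})^j$ is a sum over closed walks of length $2j$ in the vertex--edge incidence graph of $G'$. For $j\le g$, such a walk stays in a tree and uses every incidence an even number of times. The trace is then the same for $\sigma$ as for $\mathbf 1$.

Given $\lambda$, choose $g$ so that $s\mapsto\log(\lambda+s)$ is within $1/2$ of a polynomial of degree $g$ on $[0,2\Delta]$. Replacing $\sigma$ by $\mathbf 1$ then changes the left side of \eqref{lower} by at most $N$. If $\mathsf R_{\mathbf 1}$ has rank $N-h$, we obtain
\[
-2Cn-N\le\log\det(\lambda I+\mathsf R_{\mathbf 1}\mathsf R_{\mathbf 1}^{\sf T})\le h\log\lambda+N\log(1+2\Delta).
\]
Thus $h\le\eps n$ if $\lambda$ is small enough in terms of $\eps$, $\Delta$ and $m$.
\end{proof}

The second step concerns $J=\emptyset$. The \emph{closure} of a graph is the graph of all pairs whose rows lie in its row space. It has the same rank as the graph, and its cliques are bodies. A vertex is \emph{simplicial} if its neighbours form a clique. The use of Lemma \ref{alg}(a) to find simplicial vertices in the closure is taken from \cite{LNPR,Vil}.

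\begin{prop}[A surplus of edges gives a giant body]\label{body}
Assume \textup{(P3)}. Suppose that for each $\delta>0$ there is $c>0$ such that, for large $n$, $t(Y)\ge m|Y|+cn$ for all $|Y|\ge\delta n$. Then $G$ has a body with $n-o(n)$ vertices.
\end{prop}

\begin{proof}
Fix $\delta$, take the corresponding $c$, and put $\kappa=c/2$. Let $Y_0$ maximize $(m+\kappa)|Y|-t(Y)$. Comparison with the empty set gives $|Y_0|<\delta n$. Let $H=G-Y_0$ have $n'$ vertices. For $Y\subseteq V(H)$, the choice of $Y_0$ gives
\begin{equation}\label{unif}
t_H(Y)=t(Y\cup Y_0)-t(Y_0)\ge(m+\kappa)|Y|.
\end{equation}
In particular, $H$ has minimum degree at least $m+1$.

We claim that all but $o(n)$ vertices are simplicial in the closure $\bar H$ of $H$. Suppose instead that, along a subsequence, a linear number are not. For each such vertex $v$, choose a set $N_v$ of $m+1$ neighbours in $\bar H$, two of which are not adjacent in $\bar H$. Let $r=\lceil1/\kappa\rceil$.

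By Lemma \ref{basic}(a), a linear number of these vertices form a $(2r+2)$-spread set. A digraph with out-degrees at most $m+1$ has an independent set containing a fraction $1/(2m+3)$ of its vertices. So we may pass to a subset $A$ of linear size with $N_v\cap A=\emptyset$ for all $v\in A$.

We check that $t_{H-A}(Y)\ge m|Y|$ for every $Y\subseteq V(H)\setminus A$. We may assume that $Y$ is connected. Let $j$ be the number of edges from $Y$ to $A$. If $j\le1$, the inequality follows from \eqref{unif} and integrality. If $j\ge2$, the ends of these edges in $Y$ are at mutual distance more than $2r$ in $H-A$. Then $|Y|\ge jr$, so $\kappa|Y|\ge j$, and \eqref{unif} again suffices.

By Hall's theorem, $H-A$ has a spanning subgraph that can be oriented with all out-degrees equal to $m$. By Proposition \ref{rank}, the rank of $H-A$ is at least $m(n'-|A|)-o(n)$. Now add the vertices $v\in A$ one at a time, joining $v$ to $N_v$. All these graphs are subgraphs of $\bar H$, so each step raises the rank by $m+1$, by Lemma \ref{alg}(a). The final rank is at least $mn'+|A|-o(n)$, which exceeds the number of columns. This proves the claim.

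Two adjacent simplicial vertices have the same closed neighbourhood. So every component of the subgraph of $G$ induced by the simplicial vertices of $\bar H$ is a clique of $\bar H$, and hence a body of $G$. This subgraph omits at most $2\delta n$ vertices.

Given $\eta\in(0,1/4)$, choose $\delta$ so small that, by (P1), the omitted vertices meet fewer edges than (P3) requires to leave a set of size between $\eta n$ and $(1-\eta)n$. Then no union of components has a size in that range. So one component has more than $(1-\eta)n$ vertices.
\end{proof}

\begin{prop}[Stresses cover almost all edges]\label{stress}
Assume \textup{(P2)}, \textup{(P4)} and $e(G)\le mn+o(n)$, and let $J$ be admissible. Then every non-zero stress of the $J$-framework vanishes on only $o(n)$ edges.
\end{prop}

\begin{proof}
Let $\Gamma$ be the support of a non-zero stress $\omega$. Suppose that $\Gamma$ misses at least $\gamma n$ edges along a subsequence. We first note that there is $c>0$ with
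\begin{equation}\label{slack}
e_\Gamma(Z)\le m|Z|-cn\qquad\text{whenever }|Z|>\delta_0n.
\end{equation}
If $|Z|>(1-\gamma/(2m))n$, this follows from $e(\Gamma)\le mn-\gamma n+o(n)$. Otherwise it follows from $e(Z)=e(G)-t(Z^c)$ and (P4).

The graph $\Gamma$ has minimum degree at least three, so by (P2) it has more than $\delta_0n$ vertices. At least half of them are not covered by $J$. Indeed, each covered vertex has an uncovered neighbour in $\Gamma$, and no vertex is adjacent to two covered ones through edges outside $J$.

Choose a $10$-spread set $A$ of linear size among the uncovered vertices of $\Gamma$. Let $P$ consist of $A$ and its neighbours in $\Gamma$. By (P1), after shrinking $A$ by a constant factor we may assume that $\vol(P)\le cn$. Let $\Gamma'$ be $\Gamma$ without the edges that meet $A$. Since $A$ is spread, the graph $\Gamma'$ has the following properties.
\begin{itemize}
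\item[$\rhd$] There is no edge inside $P$.
\item[$\rhd$] Each vertex outside $P$ has at most one neighbour in $P$.
\item[$\rhd$] No two adjacent vertices outside $P$ both have a neighbour in $P$.
\end{itemize}

We claim that $\Gamma'$ can be oriented with out-degree zero on $P$ and at most $m$ elsewhere. If not, Hall's theorem gives a minimal set $Z\subseteq P^c$ with
\[
e_{\Gamma'}(Z)+e_{\Gamma'}(Z,P)>m|Z|.
\]
By minimality, each vertex of $Z$ has at least $m+1\ge3$ neighbours in $Z\cup P$. So $\Gamma'[Z]$ has minimum degree at least two, and no two of its vertices of degree two are adjacent. Lemma \ref{basic}(b) gives $|Z|>\delta_0n$. Now \eqref{slack} and $\vol(P)\le cn$ contradict the choice of $Z$, which proves the claim.

By Proposition \ref{rank}, the rows of $\Gamma'$ have rank at least $e(\Gamma')-o(n)$ on the columns outside $P$.

For $v\in A$, choose a vector $y$ that is parallel to no edge at $v$. This is possible because $m\ge2$. By Lemma \ref{alg}(b), the functional
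\[
x\mapsto\sum_u\omega_{uv}\la x_u-x_v,y\ra
\]
vanishes on all motions of $\Gamma$, so it lies in the row space of $\Gamma$. This functional and the rows of $\Gamma$ at $v$ are linearly independent, as one sees from the coefficients of $x_u$ for the neighbours $u$ of $v$. They involve only $v$ and its neighbours, and these sets are disjoint for different $v\in A$.

We have found $e(\Gamma)-e(\Gamma')+|A|$ independent elements of the row space that are supported on $P$. Hence $\Gamma$ has rank at least $e(\Gamma)+|A|-o(n)$. This exceeds its number of rows, a contradiction.
\end{proof}

\begin{prop}[A giant body absorbs the remaining vertices]\label{absorb}
Assume \textup{(P2)} and \eqref{maxwell}, and let $J$ be admissible. If the $J$-framework has a body with $n-o(n)$ vertices, then all its motions are trivial.
\end{prop}

\begin{proof}
After subtracting trivial motions, it suffices to consider the motions that vanish on the body. Let $X$ be the set of vertices at which all of these vanish, and suppose that $Y=X^c$ is non-empty. Then $|Y|=o(n)$. Each vertex of $Y$ has at most $m-1$ neighbours in $X$, since $m$ such neighbours would force its velocity to be zero.

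The rows of the edges meeting $Y$, restricted to the columns of $Y$, form a $t(Y)\times m|Y|$ matrix with a non-zero kernel. Since $t(Y)\ge m|Y|$, these rows have a non-trivial dependence $\omega$.

Let $K$ be the graph whose vertices are the vertices of $Y$ that meet the support of $\omega$, and whose edges are the support edges inside $Y$. Each vertex of $K$ meets at least $m+1$ support edges, so $K$ has minimum degree at least two. A vertex of degree two in $K$ has exactly $m-1$ support edges to $X$.

Call an edge of $K$ \emph{good} if neither end is covered by $J$ and its ends have no common neighbour in $X$. We claim that some good edge has both ends of degree two in $K$. By Lemma \ref{basic}(b), there are two cases. In both we use that, by (P2), a set of at most five vertices spans no more edges than it has vertices.
\begin{itemize}
\item[$\rhd$] Some component of $K$ is a cycle of length three or four. None of its vertices is covered by $J$. A common neighbour in $X$ of two consecutive vertices would give a set with too many edges. So all edges of this cycle are good.
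\item[$\rhd$] There is a path $v_0v_1v_2v_3v_4$ of vertices of degree two in $K$. Suppose that none of its edges is good. If one of them lies in a triangle, then no $v_i$ is covered by $J$. Both $v_0v_1$ and $v_1v_2$ then lie in triangles with apex in $X$, which gives a set with too many edges. Otherwise all four edges have a covered end. The covered vertices of the path belong to a single edge of $J$, which must be $v_1v_3$. This edge lies in a triangle, which is impossible.
\end{itemize}

Let $va$ be the edge given by the claim, and let $w_1,\dots,w_{m-1}$ be the neighbours of $v$ in $X$. Let $\mathcal L$ be spanned by the coordinates of $x_w$ for $w\in X$ and by the rows of the support edges that do not meet $v$. The $m+1$ support rows at $v$ are dependent modulo $\mathcal L$. By Lemma \ref{alg}(a), $\mathcal L$ therefore contains $\la x_a-x_{w_i},q_a-q_{w_i}\ra$ for each $i$.

The vertex $a$ has a neighbour $w_0\in X$, because $m\ge2$. Since $va$ is good, $w_0$ differs from $w_1,\dots,w_{m-1}$. Moreover $q_{w_0}\ne q_{w_i}$ for $i\ge1$, as otherwise an edge of $J$ would lie on a cycle of length four. Every motion that vanishes on $X$ thus has $x_a$ orthogonal to the $m$ independent vectors $q_a-q_{w_i}$, $0\le i\le m-1$. Hence $a\in X$, a contradiction.
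\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Only sufficiency needs proof. Suppose that infinitely many $G_n$ satisfy \eqref{maxwell} and are not rigid. By (P1), we may pass to a subsequence of these along which $e(G)/n$ converges. The limit is at least $m$.

Suppose first that the limit exceeds $m$. If $Y^c$ is small, then by (P1)
\[
t(Y)\ge e(G)-\vol(Y^c)\ge m|Y|+cn
\]
for some $c>0$. Together with (P4), this verifies the hypothesis of Proposition \ref{body}. Proposition \ref{absorb} with $J=\emptyset$ then shows that $G$ is rigid, a contradiction.

Now suppose that $e(G)=mn+o(n)$. Choosing one edge at each vertex of a $12$-spread set gives an admissible $J$ with $|J|\ge\eps n$, for some $\eps>0$. If the $J$-framework has no non-zero stress, then its rank is $e(G)\ge mn-\binom{m+1}2$, and $G$ is rigid. So it has a non-zero stress $\omega$.

Let $S=\{e\in J\colon\omega_e\ne0\}$. By Proposition \ref{stress}, $|J\setminus S|=o(n)$. By Lemma \ref{alg}(b), every motion satisfies $x_u=x_v$ for $uv\in S$.

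Let $H$ be obtained from $G$ by deleting the ends of the edges in $J\setminus S$ and contracting the edges in $S$. The vertices of $H$ lie at generic points, and every motion of the $J$-framework induces a motion of $H$. The graph $H$ is simple, has between $n/3$ and $n$ vertices, and inherits (P1) and (P3).

Let $Y\subseteq V(H)$ contain $s$ contracted vertices, and let $\widetilde Y$ be its preimage in $G$. Then $|Y|=|\widetilde Y|-s$, and so
\begin{equation}\label{gain}
t_H(Y)-m|Y|\ge t(\widetilde Y)-m|\widetilde Y|+(m-1)s-o(n).
\end{equation}
Choose $\delta'<\eps/4$ such that sets of at most $\delta'n$ vertices have volume at most $\eps n/4$. If $|\widetilde Y|>(1-\delta')n$, then
\[
s\ge3\eps n/4-o(n),\qquad t(\widetilde Y)\ge mn-\eps n/4-o(n),
\]
and the right side of \eqref{gain} is at least $\eps n/2-o(n)$. For all other $Y$ of linear size, (P4) gives a linear lower bound.

Proposition \ref{body} therefore applies to $H$. The preimage of the resulting body is a body of the $J$-framework with $n-o(n)$ vertices. By Proposition \ref{absorb}, all motions of the $J$-framework are trivial. Hence $G$ is rigid, which is again a contradiction.
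\end{proof}

\section{Proof of the Main Theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{main}]
If $L_{\delta_1n}(n)>0$, then $\UG$ is not rigid, by \eqref{line} and \eqref{maxwell}.

Conversely, suppose that along a subsequence, with probability bounded away from zero, $L_{\delta_1n}(n)=0$ and $\UG$ is not rigid. Proposition \ref{typ} and Lemma \ref{small}(b) provide countably many events that hold whp, as it suffices to take $\delta=1/i$ and $r=i$ for integers $i$. By a diagonal choice, we find a sequence of non-rigid graphs that satisfies (P1)--(P4) and has $t(Y)\ge m|Y|$ for $|Y|\le\delta_1n$. By (P4) and Condition \ref{cond}(3), these graphs satisfy \eqref{maxwell}. This contradicts Theorem \ref{det}.

It follows that
\[
\P(\UG\text{ is rigid})=\P(L_{\delta_1n}(n)=0)+o(1).
\]
By Theorem \ref{poi}, Lemma \ref{small}(a) and \eqref{simple}, the right side tends to $\lim_ke^{-\Lambda_k}=e^{-\Lambda}$. The enumeration follows from \eqref{simple}, since each simple graph corresponds to $\prod_vd_v!$ of the $(\ell_n-1)!!$ pairings.

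We also justify Remark \ref{rem}. If $\Phi(\alpha)>0$, then Theorem \ref{alloc} with $W=m$ gives whp a set with $t(Y)\le m|Y|-cn$. The rank is then at most $t(Y)+m(n-|Y|)\le mn-cn$.

If $n_m/\sqrt n\to\infty$, fix a set of $\lfloor a\sqrt n\rfloor$ vertices of degree $m$. As in Theorem \ref{poi}, the number of edges inside this set converges to $\Poi(m^2a^2/(2d))$. Each such edge is a line, and we let $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
If all degrees are at least $2m$, then $n_m=0$, $p_{m+1}=0$ and $d\ge2m$. Let $B_1,\dots,B_m$ be independent $\Bin(2,\alpha)$ variables. For $\alpha\in(0,1)$,
\[
\E[(m-\Bin(D,\alpha))_+]\le\E\Big[\Big(\sum_{i=1}^m(1-B_i)\Big)_+\Big]<\sum_{i=1}^m\E[(1-B_i)_+]=m(1-\alpha)^2.
\]
The strict inequality uses $m\ge2$. So Condition \ref{cond} holds with $\rho=0$, and the first statement follows from Theorem \ref{main}.

Tanigawa \cite{Tan} proved that a graph $G$ is globally rigid in $\R^m$ if $G-v$ is rigid in $\R^m$ for every vertex $v$. By the diagonal argument above, it suffices to consider $k$-regular graphs $G_n$ satisfying (P1)--(P4), choose arbitrary vertices $v=v_n$, and show that $G_n-v$ is rigid for large $n$.

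The graphs $G_n-v$ also satisfy (P1)--(P4), and they have $kn/2-k\ge m(n-1)-\binom{m+1}2$ edges. Single vertices have degree at least $k-1\ge m$. For $2\le|Y|\le\delta_0n-1$, property (P2) and $k\ge m+2$ give
\[
t_{G_n-v}(Y)=k|Y|-e(Y\cup\{v\})\ge(m+2)|Y|-\tfrac{21}{20}(|Y|+1)\ge m|Y|.
\]
Larger sets are covered by (P4). So \eqref{maxwell} holds, and Theorem \ref{det} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
(a) We may assume that $2M/n\to d\ge2m$. Let $D$ be $\Poi(\lambda)$ conditioned to be at least $m+1$, where $\lambda>0$ is chosen so that $\E[D]=d$.

The degree sequence of our graph has a law proportional to $\P(\CM\text{ is simple})/\prod_vd_v!$. Without the simplicity factor, this is the law of $n$ independent truncated Poisson variables with mean $2M/n$, conditioned on having sum $2M$. By the local limit theorem, the conditioning event has probability of order $n^{-1/2}$. Chebyshev's inequality then shows that Condition \ref{cond}(1) holds in probability. By \eqref{simple}, the simplicity factor changes the law by a bounded density, so the same is true for our graph.

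Given its degrees, the graph is $\UG$. Conditions \ref{cond}(2) and (3) hold with $\rho=0$, so it remains to check (4). Differentiating \eqref{Phi} gives $\Phi'(\alpha)=d\,(F(\alpha)-\alpha)$, where
\[
F(\alpha)=\frac1d\,\E\big[D\,\mathbf 1_{\{\Bin(D-1,\alpha)\ge m\}}\big]=\frac{\P(\Poi(\lambda\alpha)\ge m)}{\P(\Poi(\lambda)\ge m)}.
\]
Here $F(0)=F'(0)=0$, $F(1)=1$ and $F'(1)=m(m+1)p_{m+1}/d$. The derivative $F'(\alpha)$ is proportional to $\alpha^{m-1}e^{-\lambda\alpha}$, so it is unimodal.

If $F'(1)\ge1$, then $F(\alpha)<\alpha$ on $(0,1)$, and hence $\Phi(0)>\Phi(1)=0$. This is impossible, as $\Phi(0)=m-d/2\le0$. So $F'(1)<1$, and $F(\alpha)-\alpha$ is first negative and then positive on $(0,1)$. Thus $\Phi$ first decreases and then increases, and it is negative on $(0,1)$. Theorem \ref{main} now proves (a).

(b) For $c>c_m$, the $(m+1)$-core whp has a linear number of vertices and a bounded average degree that exceeds $2m$ \cite{PSW,CSW,FR}. Given its vertex set and its number of edges, it is uniform among the graphs of minimum degree at least $m+1$. So (a) applies.
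\end{proof}

\end{document}
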